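# Robust learning of monotone single-index models under every log-concave design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ have an unknown log-concave distribution on $\mathbb R^d$, and let the response $Y$ be arbitrary. We give a polynomial-time algorithm that returns a monotone single-index model whose error is within a constant factor of the best such model, plus $\varepsilon$. The link is unknown and may be discontinuous, the result holds for every $L^q$ loss, and the sample size is linear in $d$. For general monotone links, a constant factor was previously known only for Gaussian $X$, with a sample size quadratic in $d$. We also estimate a structured index at the Gaussian rate of the generalized Lasso under every isotropic log-concave design, with no bias when the model is correct.

## 1. Introduction

For Gaussian $X$, the generalized Lasso recovers the index $w^*$ of a model $Y\approx\sigma(\langle w^*,X\rangle)$ without knowing the link $\sigma$ [PV]. Genzel and Kutyniok [GK] analyzed it for non-Gaussian designs and misspecified responses. Their bound contains a bias, the mismatch covariance, which need not vanish even when the single-index model is exact. They asked for a consistent method that does not use the distribution of $X$.

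The underlying question is whether an efficient method, knowing neither the link nor the design, can have an error governed only by how wrong the single-index model is. We answer yes for all monotone links and all log-concave designs, both for prediction and for estimation.

### 1.1 Prediction with arbitrary responses

Let $\mathcal M_B$ be the class of functions $x\mapsto\sigma(\langle w,x\rangle)$ with $w\in\mathbb R^d$, $\sigma$ nondecreasing and $|\sigma|\le B$. Put
$$\mathrm{opt}=\inf_{f\in\mathcal M_B}\|Y-f(X)\|_q .$$

**Theorem 1.** For every $q\in[1,\infty)$ there are a constant $C_q$ and a randomized algorithm with the following property. Let $X$ have any log-concave density on $\mathbb R^d$, and let $Y\in L^q$ be arbitrary. Given $B,\varepsilon>0$ and $n=d\,\lceil(2+B/\varepsilon)^{C_q}\rceil$ independent samples, the algorithm runs in time $\mathrm{poly}(n)$. With probability at least $0.9$ it returns $\hat f\in\mathcal M_B$ with
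$$\|Y-\hat f(X)\|_q\le C_q\,\mathrm{opt}+\varepsilon .$$

The factor $C_q$ does not depend on $B$, so unbounded links are covered by clipping. If $\mathbb E|f(X)|^{q+\zeta}\le M$ with $\zeta>0$, clipping at $B=(M/\varepsilon^q)^{1/\zeta}$ changes $f$ by at most $\varepsilon$ in $L^q$. This includes all monotone Lipschitz links, such as ReLUs with arbitrary bias.

Isotron [KS, KKKS] treats correctly specified Lipschitz models. The best earlier results for arbitrary responses are listed below, with $q=2$ and $\mathrm{OPT}=\mathrm{opt}^2$.

| Work | Design | Link | Squared error, up to $+\varepsilon$ |
|---|---|---|---|
| [GGKS] | bounded second moments | unknown, 1-Lipschitz, weights of norm at most $R$ | $O(R\sqrt{\mathrm{OPT}})$ |
| [ZWDD1] | includes isotropic log-concave | unknown, $b$-Lipschitz, slope at least $a$ on $[0,\infty)$ | $\mathrm{poly}(b/a)\,\mathrm{OPT}$ |
| [GV], [ZWDD2] | Gaussian | known: biased ReLU, resp. monotone | $O(\mathrm{OPT})$ |
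| [WZDD] | Gaussian | unknown, monotone | $O(\mathrm{OPT})$, with $n\propto d^2$ |
| [Z] | log-concave | halfspaces, binary labels | $O(\mathrm{OPT})$, with $n$ polynomial in $d$ |
| **Theorem 1** | **log-concave** | **unknown, monotone** | $O(\mathrm{OPT})$, with $n\propto d$ |

Wang, Zarifis, Diakonikolas and Diakonikolas [WZDD] record that going beyond the Gaussian was open even for a known link, such as a general threshold or ReLU. The threshold case was settled recently by Zheng [Z]; see also [WPL] on agnostic classification under log-concave designs. To our knowledge the regression problem remained open.

Under standard hardness assumptions, the factor cannot be $1$ even for Gaussian $X$ [DKR], and no constant is attainable without assumptions on the design [DKMR].

### 1.2 Estimation of a structured index

Theorem 1 counts all noise as error. The next theorem averages out centered noise and exploits a convex prior.

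**Theorem 2.** Let $X$ be isotropic and log-concave in $\mathbb R^d$, $d\ge2$, and let $|Y|\le1$. Let $w^*$ be a unit vector in a closed convex set $\mathcal K$, and put $S=\langle w^*,X\rangle$. Let $\sigma$ be nondecreasing with $|\sigma|\le1$ and $\mathbb E[\sigma(S)S]\ge\gamma>0$. Define
$$\Delta=\|\mathbb E[Y\mid X]-\sigma(S)\|_2,\qquad \mathcal C=\operatorname{cone}(\mathcal K-w^*)\cap B_2^d .$$
Let $W\ge1$ satisfy, for all $m$ and independent random signs $\xi_i$,
$$\mathbb E\sup_{v\in\mathcal C}\Big|\frac1{\sqrt m}\sum_{i=1}^m\xi_i\langle X_i,v\rangle\Big|\le W.$$
Given $\mathcal K,\gamma,W$ and $\delta\in(0,1)$, an algorithm uses at most $(2/\gamma)^CW^2/\delta^2$ samples and returns $\hat w$ such that, with probability at least $0.9$,
$$|\hat w-w^*|\le\delta+(2/\gamma)^C\Delta .$$
Here $C$ is absolute. The algorithm performs at most $(2/\gamma)^C\log(2/\delta)$ projections onto $\mathcal K\cap B_2^d$ and otherwise runs in polynomial time.

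For fixed $\gamma$ the error is thus $O(W/\sqrt n+\Delta)$. One may always take $W=\sqrt d$. If $w^*$ is $s$-sparse and $\mathcal K=\|w^*\|_1B_1^d$, one may take $W=C\sqrt s\log d$. If $X$ is also $O(1)$-sub-Gaussian, Talagrand's comparison theorem allows $W$ of the order of one plus the Gaussian width of $\mathcal C$. This is the rate of [PV] and [GK].

The bias $\Delta$ vanishes whenever the model is correct. Unbounded responses $Y=\sigma(S)+\text{independent noise}$ are covered by using $\tanh Y$.

Rates of this kind were known for Gaussian [PV], elliptical [GMW] and known [YBL] designs. For an unknown design, [DSBR] obtain the rate $n^{-1/3}$, up to logarithms, for sparse indices. In fixed dimension, [BGH] obtain root-$n$ asymptotics under smoothness assumptions. Unlike [PV], we require monotonicity, and we have not optimized the power of $\gamma$.

### 1.3 Method

Section 3 contains the main structural idea. It suffices to find a direction that is nearly optimal for $O(\log(1/\varepsilon))$ classification problems. These come from thresholding $Y$ at one random level in each dyadic range of quantiles. Section 4 locates the centroid of a misclassified region despite label noise. Section 5 feeds these centroids to a perceptron, which solves all the classification problems with one direction. Section 6, which is independent of Sections 3–5, proves Theorem 2.

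Several ingredients have antecedents. Thresholded labels are used for initialization in [GV, ZWDD2, WZDD]. Section 4 uses a weighting program from robust statistics [SCV] and an entropy argument for decision trees [KM]. It also uses the dual program of zonoid depth [KoM], which Zheng [Z] uses to enclose a cap. Zheng estimates centroids through sum-of-squares methods and Letwin's variance inequality; our tree construction needs neither, and this gives the linear sample size. Section 6 uses the classical device of differencing nearby observations [Y].

## 2. Preliminaries

The letters $c,C$ denote positive absolute constants, and $\lesssim$ hides such a constant. Halfspaces are affine and may be open or closed. We identify a subset of $\mathbb R^d$ with the event that $X$ lies in it. Time is counted in real arithmetic operations. Convex programs need only be solved to inverse-polynomial accuracy.

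We use the following standard facts. See [LV] for (L1)–(L3), and [ALPT, SV] for (L4).

* **(L1)** Affine images and conditioning on convex sets preserve log-concavity. For convex $K$, the function $t\mapsto P(K\cap\{\langle v,X\rangle\le t\})$ is log-concave.
* **(L2)** A real log-concave variable $Z$ has density at most $1/\mathrm{sd}(Z)$, and $P(Z\ge\mathbb EZ)\ge1/e$.
* **(L3)** An isotropic log-concave density in dimension one or two satisfies $c\mathbf 1_{\{|x|\le c\}}\le f(x)\le Ce^{-c|x|}$.
* **(L4)** For $\tau\in(0,1)$ and $n\ge d(2/\tau)^C$ isotropic log-concave samples, $\mathbb E\|n^{-1}\sum_iX_iX_i^\top-I\|\le\tau$.

**Lemma 3.** Let $Z,Z'$ be real log-concave variables.

(a) If $P(|Z|\le t)\ge\beta$, then $\|Z\|_2\le5t\beta^{-3/2}$.

(b) Suppose $\mathbb EZ=0$ and $\mathbb EZ^2=1$, and that $|\mathbb EZ'|\ge1/20$ or $\mathbb EZ'^2\ge2$. Then the two distribution functions differ somewhere by at least an absolute constant $c_0>0$.

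*Proof.* (a) By (L2), $\mathrm{sd}(Z)\le2t/\beta$. By Chebyshev's inequality, $|\mathbb EZ|\le t+\mathrm{sd}(Z)/\sqrt\beta$.

(b) Suppose the distribution functions differ by at most $k\le1/100$. Then $P(|Z'|\le2)\ge1/2$, so both variables have bounded fourth moments by (a) and (L3). Integrating tails, their first and second moments differ by at most $C\int_0^\infty(1+t)\min(k,t^{-4})\,dt\lesssim\sqrt k$. Hence $k\ge c$. ∎

## 3. A few level sets control the whole loss

For $w\ne0$, let $F_w$ be the distribution function of $\langle w,X\rangle$. The *rank* $U_w=F_w(\langle w,X\rangle)$ is uniform on $[0,1]$. Fix $w^*\neq 0$ and write $U_*=U_{w^*}$. For any uniform variable $U$ on the same probability space, put
$$\chi_U(u)=P(U_*\le u<U)=P(U\le u<U_*)\le\min(u,1-u).$$
Write $\chi_w=\chi_{U_w}$. The *blocks* are
$$\mathcal B_j=(2^{-j-1},2^{-j}],\qquad\mathcal B_{-j}=(1-2^{-j},1-2^{-j-1}],\qquad j\ge1.$$
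Negating $w$ and $w^*$ reflects the ranks about $1/2$. Statements about the lower blocks therefore transfer to the upper ones.

**Lemma 4.** (a) If $u\le1/2$, $\delta>0$, $\chi_w(u)\le\delta$ and $x\ge0$, then
$$P\big(\min(U_w,U_*)\le u-x,\ \max(U_w,U_*)>u\big)\le4\delta\,2^{-x/(8\delta)}.$$

(b) If $u,v$ lie in the closure of one block, then $\chi_w(v)\lesssim\chi_w(u)$.

*Proof.* Let $a$ and $b$ be the quantile functions of $T=\langle w,X\rangle$ and $S=\langle w^*,X\rangle$. Since $F_w$ and $1-F_w$ are log-concave, $ua'(u)$ is nondecreasing and $(1-u)a'(u)$ is nonincreasing. Hence
$$a'(v)\le4a'(u),\qquad a'(u)\le(v/u)\,a'(v)\qquad(0<u\le v\le3/4),\tag{1}$$
and the same holds for $b$.

(a) By symmetry between $S$ and $T$, it suffices to bound $P(U_w\le u-x,\ U_*>u)$ by $2\delta\,2^{-x/(8\delta)}$. This is trivial if $x\ge u$ or $\delta\ge1/8$.

Otherwise consider the log-concave function $\varphi(t)=P(T\le t,\ U_*>u)$. It satisfies $\varphi(a(u))\le\delta$ and $\varphi(a(u+2\delta))\ge2\delta$. By (1),
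$$\frac{a(u)-a(u-x)}{a(u+2\delta)-a(u)}\ge\frac{x}{8\delta}.$$
Log-concavity now gives $\varphi(a(u-x))\le\delta\,2^{-x/(8\delta)}$.

(b) Let the closed block be $[p,2p]$, with $p\le1/4$. If $S$ and $T$ are proportional, then $\chi_w(t)=0$ throughout the block or $\chi_w(t)=t$ throughout it, and the claim holds. It also holds if $\chi_w(u)\ge p/2$. So assume that $(S,T)$ has a planar log-concave density $f$ and that $\chi_w(u)<p/2$.

Let $K\subset\mathbb R^2$ be convex, $A\subset K$ and $x_0\in K$. Then
$$P(K)\ge\frac14\int_Af\Big(\frac{x_0+x}2\Big)dx\ge\frac14\sqrt{\frac{f(x_0)}{\sup_Af}}\;P(A).$$
Thus $P(A)\gtrsim P(K)$ implies $\sup_Af\gtrsim\sup_Kf$.

Put $K_S=\{U_*\le3p\}$ and $K_T=\{U_w\le3p\}$. Their intersection has probability at least $u-\chi_w(u)\ge p/2$, so $\sup_{K_T}f\lesssim\sup_{K_S}f$. Consider the slab $\{p/4\le U_*\le p/2\}$ if $u\le v$, and the slab $\{5p/2\le U_*\le3p\}$ if $u>v$. By the same principle, the slab contains a point $z=(z_1,z_2)$ with
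$$f(z)\gtrsim\sup_{K_S\cup K_T}f .$$

By (1), $\lambda=(b(u)-z_1)/(b(v)-z_1)$ lies in $[c,1]$. The map $h(x)=z+\lambda(x-z)$ satisfies $f(h(x))\ge f(z)^{1-\lambda}f(x)^\lambda\gtrsim f(x)$ on $K_S\cup K_T$.

The wedges $\{S\le b(v),\,T>a(v)\}$ and $\{S>b(v),\,T\le a(v)\}$ lie in $K_S\cup K_T$, and each has probability $\chi_w(v)$. Their images under $h$ therefore have probability $\gtrsim\chi_w(v)$. For some $t$, these images are
$$\{S\le b(u),\,T>t\}\qquad\text{and}\qquad\{S>b(u),\,T\le t\}.$$
The first has probability at most $\chi_w(u)$ if $t\ge a(u)$, and the second does if $t\le a(u)$. ∎

Fix a nondecreasing $Q:[0,1]\to[0,1]$. For a power of two $\delta\le|\mathcal B_j|$, cut $\mathcal B_j$ into intervals $I=(s,t]$ of length $\delta$. Put
$$Q_I=Q(t)-Q(s),\qquad\Phi_j(\delta)=\delta\sum_IQ_I^q.$$
Clearly
$$\Phi_j(\delta)\le\delta,\qquad\Phi_j(\delta)\le2^q\,\Phi_j(\delta/2).\tag{2}$$

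The next two results show that $\Phi_j(\delta)$ is the cost of misclassifying a mass of order $\delta$ in block $j$. A linear form pays at most this cost. Arbitrary noise pays at least this cost if it spoils most levels.

**Proposition 5.** For $1\le|j|\le J$, let $\delta_j\le|\mathcal B_j|$ be a power of two. Suppose that $\chi_w(u_j)\lesssim\delta_j$ for some $u_j\in\mathcal B_j$. Then
$$\|Q(U_w)-Q(U_*)\|_q\le C_q\Big(\sum_j\Phi_j(\delta_j)\Big)^{1/q}+2^{(1-J)/q}.$$

*Proof.* Let $V=\min(U_w,U_*)$ and $V'=\max(U_w,U_*)$. Cut each $\mathcal B_j$ into intervals of length $\delta_j$. Outside an event of probability at most $2^{1-J}$, these intervals cover $[V,V']$. In that case $Q(V')-Q(V)$ is at most the sum of $Q_I$ over the intervals that meet $[V,V']$. By reflection, it suffices to bound the part of this sum with $j>0$.

For $I=(s,t]\subset\mathcal B_j$ and integers $m,k\ge0$, let
$$E_{I,m,k}=\{V\in\mathcal B_{j+m},\ \ V\in I-k\delta_j,\ \ V'>s\}.$$
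The sum in question is almost surely $\sum_{m,k}\sum_IQ_I\mathbf 1_{E_{I,m,k}}$.

Lemma 4(b) gives $\chi_w(s)\lesssim\delta_j$. Lemma 4(a) then gives $P(E_{I,m,k})\lesssim\delta_je^{-ck}$ for $k\ge1$. For $k=0$ the probability is at most $2\delta_j$.

If $m\ge2$ and the event is nonempty, then $k\delta_j\ge|\mathcal B_j|/2$. In that case we also have
$$P(E_{I,m,k})\le2|\mathcal B_{j+m}|\le4k\,2^{-m}\delta_j.$$
Taking the geometric mean of the two bounds, in all cases
$$P(E_{I,m,k})\lesssim\delta_je^{-c(m+k)}.$$

For fixed $(m,k)$ these events are disjoint, because $V$ determines first $j$ and then $I$. Therefore
$$\Big\|\sum_IQ_I\mathbf 1_{E_{I,m,k}}\Big\|_q^q\lesssim e^{-c(m+k)}\sum_j\Phi_j(\delta_j).$$
Sum over $(m,k)$ by Minkowski's inequality. ∎

**Lemma 6.** For any uniform variable $U$ there are numbers $o_j\ge0$, with $\sum_jo_j\le\|Q(U)-Q(U_*)\|_q^q$, that have the following property. Suppose $\Phi_j(\delta)>o_j$, and pick one of the intervals $I=(s,t]$ of length $\delta$ in $\mathcal B_j$ with probability proportional to $Q_I^q$. Then $\chi_U(t)\le3\delta$ with probability at least $1/2$.

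*Proof.* Let $\pi_j$ be the nearest-point map onto the closure of $\mathcal B_j$. Put $o_j=\mathbb E|Q(\pi_jU)-Q(\pi_jU_*)|^q$. Monotonicity of $Q$ gives $\sum_j|Q(\pi_jU)-Q(\pi_jU_*)|\le|Q(U)-Q(U_*)|$. Since $q\ge1$, this bounds $\sum_jo_j$ as claimed. In the same way,
$$o_j\ge\sum_{I=(s,t]}Q_I^q\,P(U_*\le s,\ U>t).$$
If $\chi_U(t)>3\delta$, the corresponding probability is at least $\chi_U(t)-\delta>2\delta$. Such intervals therefore carry at most a fraction $o_j/(2\Phi_j(\delta))$ of the weight. ∎

## 4. Locating a centroid despite label noise

### 4.1 One sample serves all queries

In Sections 4 and 5 we assume
$$|\mathbb EX|\le1,\qquad I\preceq\operatorname{Cov}X\preceq2I.$$
By (L4), an affine map computed from $O(d)$ separate samples achieves this with probability $0.99$. Such a map preserves $\mathcal M_B$.

Attach an independent uniform tie-breaker to each label, and order the resulting pairs lexicographically. A *label event* is an upper or lower ray in this order. A *$k$-cell* is an intersection of at most $k$ halfspaces and at most one label event.

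Hats denote empirical quantities. A sample is *$(k,\tau)$-accurate* if
$$|(\hat{\mathbb E}-\mathbb E)\,fg\,\mathbf 1_A|\le\tau$$
for all $k$-cells $A$ and all affine functions $f,g$ whose coefficient vectors have norm at most one.

**Lemma 7.** For $k\ge2$ and $\tau\le1/2$, a sample of size at least $d(k/\tau)^C$ is $(k,\tau)$-accurate with probability at least $0.99$.

*Proof.* By polarization and rescaling $\tau$, it suffices to obtain error $O(\tau)$ for $f=g$. Let $\psi=\min(f^2,1/\tau)$. The events $A\cap\{f^2>t\}$ have VC dimension $O(dk\log k)$. Integrating the VC inequality over $t\in[0,1/\tau]$ gives $|(\hat{\mathbb E}-\mathbb E)\psi\mathbf 1_A|\le\tau$, uniformly in $f$ and $A$.

By (L4) and the variance bound for the sample mean, also $|(\hat{\mathbb E}-\mathbb E)f^2|\le\tau$ uniformly. The remainder $f^2-\psi$ is nonnegative, and $\mathbb E(f^2-\psi)\le\tau\,\mathbb Ef^4\lesssim\tau$. The two uniform bounds then give $\hat{\mathbb E}(f^2-\psi)\lesssim\tau$. This controls the remainder on every $A$. ∎

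### 4.2 The centroid algorithm

Call a point $z$ *central* for a convex set $G$ of positive probability if
$$|f(z)-\mathbb E[f\mid G]|\le\tfrac1{10}\,\mathrm{sd}(f\mid G)\qquad\text{for all affine }f.$$
By (L2), a central point has two properties.

* **(C1)** If an affine $f$ is nonnegative on $G$, then $f(z)\ge0.4\,\mathrm{sd}(f\mid G)$. Indeed, a nonnegative variable with density at most $1/s$ has mean at least $s/2$.
* **(C2)** Every halfspace containing $z$ has probability at least $1/e-1/10>1/4$ given $G$.

**Proposition 8.** There are absolute constants $\eta,C>0$ and a deterministic algorithm with the following property. Its input is $p\in(0,1/2]$, a halfspace $K_0$, a label event $L$, and a $(C\log(1/p),p^C)$-accurate sample of size $n$. It runs in time $\mathrm{poly}(n,1/p)$. If a halfspace $H$ satisfies
$$P(K_0\cap H)\ge p,\qquad P(K_0\cap(L\triangle H))\le\eta\,P(K_0\cap H),$$
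then the algorithm returns a central point for $K_0\cap H$.

*Proof.* We subdivide $K_0$ until $L$ has constant density in some piece, where averaging works. We then pass the answer back up through the subdivision.

Call a polyhedron $K$ *good* if
$$P(K\cap(L\triangle H))\le5\eta\,P(K\cap L),$$
and *dense* if $\hat P(L\mid K)\ge1/10$. The algorithm can test density but not goodness. The constants $c_1,\beta,T,C_1$ below do not depend on $\eta$, which is chosen small after them.

*Sampling errors.* We condition only on $O(\log(1/p))$-cells of probability at least $p_0=p^{O(1)}$, with $p_0$ specified in Step 2. On such a cell $A$, Lemma 3(a) gives $\mathbb Ef^2\mathbf 1_A\gtrsim p_0^4$ for every affine $f$ with unit coefficient vector.

Take the accuracy to be a sufficiently high power of $p$. Then empirical probabilities of cells have error at most $\eta^2p_0$. Conditional second moments of all affine functions have relative error at most $\eta^2$. By polarization, conditional means have error $O(\eta^2)$ standard deviations. We call these errors *negligible*.

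**Step 1: splitting.** *If $K$ is good and not dense, we can find a halfspace $D$ with*
$$c_1\le\hat P(D\mid K\cap L)\le1-c_1,\qquad|\hat P(D\mid K\cap L)-\hat P(D\mid K)|\ge c_1,\tag{3}$$
*where $c_1=c_0/8$.*

In this step, use affine coordinates in which the sample points in $K$ have mean zero and identity covariance. Let $x_1,\dots,x_N$ be the sample points in $K\cap L$. Let $\Omega$ be the set of probability vectors with entries at most $1/((1-10\eta)N)$.

The uniform distribution $\omega^\circ$ on the points $x_i\in H$ belongs to $\Omega$. Any two members of $\Omega$ are within $O(\eta)$ in total variation. Compute a saddle point $(\omega,M)$ of the semidefinite program
$$\Lambda=\min_{\omega\in\Omega}\ \max_{M\succeq0,\ \operatorname{tr}M=1}\ \sum_i\omega_i\,x_i^\top Mx_i .$$
The candidate directions are an orthonormal eigenbasis of $M$ and the direction of $m=\sum_i\omega_ix_i$. We claim that some candidate unit vector $v$ satisfies
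$$\mathbb E[\langle v,X\rangle^2\mid K\cap H]\ge3\qquad\text{or}\qquad\mathbb E[\langle v,X\rangle\mid K\cap H]\ge1/10.\tag{4}$$

Suppose $\Lambda>4$. Then $\sum_i\omega_i^\circ x_i^\top Mx_i>4$, so some eigenvector has second moment greater than $4$ under $\omega^\circ$. Since $P(L\mid K\cap H)\ge1-O(\eta)$, the first alternative holds.

Suppose $\Lambda\le4$. Write $H=\{\langle v^*,x\rangle\ge s\}$ with $|v^*|=1$. Since $P(H\mid K)\le0.11$, (L2) gives $s\ge1/4$. The measure $\omega$ puts mass $O(\eta)$ outside $H$, so Cauchy–Schwarz gives
$$|m|\ge\langle m,v^*\rangle\ge1/4-O(\sqrt\eta)\ge1/5.$$
Take $v=m/|m|$, and suppose the first alternative fails. Then $\langle v,\cdot\rangle$ has bounded second moment under each of
$$\omega,\qquad\omega^\circ,\qquad P(\,\cdot\mid K\cap L\cap H),\qquad P(\,\cdot\mid K\cap H).$$
Its means under consecutive measures differ by $O(\sqrt\eta)$. For the outer pairs this follows from Cauchy–Schwarz, and for the middle pair the difference is negligible. So the second alternative holds.

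By (4) and Lemma 3(b), the distribution functions of $\langle v,X\rangle$ given $K$ and given $K\cap H$ differ somewhere by at least $c_0$. The laws given $K\cap H$ and given $K\cap L$ are $O(\eta)$-close in total variation. Hence the empirical distribution functions on $K$ and on $K\cap L$ differ by at least $4c_1$ at some threshold.

If the latter function lies outside $[c_1,1-c_1]$ there, move the threshold until it first enters this interval. Its jumps are negligible, so the gap remains at least $2c_1$. Trying all candidates and thresholds therefore finds $D$.

**Step 2: the tree.** Starting from $K_0$, run Step 1 at each non-dense node $K$. If it finds $D$ satisfying (3), give $K$ the children $K\cap D$ and $K\setminus D$. Stop at depth
$$k_0=\lceil8c_1^{-2}\log(2/p)\rceil.$$
The tree has $\mathrm{poly}(1/p)$ nodes. By induction, each node has $P(K\cap L)\ge2p_0$, where $p_0=(c_1/2)^{k_0}p/4$.

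*Some path from the root consists of good nodes and ends at a dense leaf.* To prove this, fix the tree and draw a fresh point from $P(\,\cdot\mid K_0\cap L)$. Let $K_0,K_1,\dots$ be its path, stopped at a leaf. The ratio
$$\frac{P(K_i\cap(L\triangle H))}{P(K_i\cap L)}$$
is a nonnegative martingale with initial value at most $\eta/(1-\eta)$. By the maximal inequality, all nodes on the path are good with probability at least $3/4$.

Next, $R_i=\log P(L\mid K_i)$ is nonpositive, and $R_0\ge\log(p/2)$. At a split, its expected increment is the relative entropy between Bernoulli laws with parameters $P(D\mid K_i\cap L)$ and $P(D\mid K_i)$. By (3) and Pinsker's inequality, this is at least $c_1^2/2$. The expected length of the path is therefore at most $k_0/4$.

So with probability at least $1/2$, the path is good and has length less than $k_0$. By Step 1, its leaf is then dense.

**Step 3: an envelope gives a central point.** Call $E$ an *envelope* of $K$ if $E$ is a halfspace or $\mathbb R^d$, and
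$$\hat P(K\cap E)\le C_1\hat P(K\cap L),\qquad\hat P(E\mid K\cap L)\ge0.999.$$
The constant $C_1\ge10$ is fixed in Step 4. This condition can be tested, and $\mathbb R^d$ is an envelope of every dense node.

*If $K$ is good and $E$ is an envelope, the mean of the sample points in $A=K\cap L\cap E$ is central for $G=K\cap H$.*

Indeed, $P(G\setminus A)\le0.002\,P(G)$ and $P(A\setminus G)\lesssim\eta P(G)$. Let $f$ be affine with mean zero and variance one given $G$. Chebyshev's inequality on $G$ shows that $P(|f|\le2\mid K\cap E)\ge1/(2C_1)$.

Since $K\cap E$ is convex, Lemma 3(a) gives $\mathbb Ef^2\mathbf 1_{K\cap E}\le C'P(G)$, with $C'$ depending only on $C_1$. Applying Cauchy–Schwarz on $G\setminus A$ and on $A\setminus G$,
$$|\mathbb Ef\mathbf 1_A|\le\big(\sqrt{0.002}+C\sqrt{C'\eta}\big)P(G)\le P(G)/20 .$$
Now divide by $P(A)\ge0.998\,P(G)$. The sampling error is negligible.

**Step 4: a central point of a child gives an envelope of the parent.** Let $K$ and its child $K'$ be good, and let $z'$ be central for $K'\cap H$. Put $G=K\cap H$. Minimize $\hat{\mathbb E}\,\ell_+\mathbf 1_K$ over affine $\ell$ with $\ell(z')\ge1$ and coefficient norm at most $C/p_0$. This is a convex program. We claim that its solution satisfies
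$$\mathbb E\,\ell_+\mathbf 1_K\le3P(G).\tag{5}$$

Write $H=\{S\ge s\}$, where $S$ is a linear form of unit norm. The function $\Psi(t)=P(K\cap\{S\ge t\})$ is log-concave. Taking a tangent to $\log\Psi$ at $s$ gives
$$\Psi(t)\le P(G)\,e^{-\lambda(t-s)}\qquad\text{for all }t,$$
where $0\le\lambda\le Ce^{-c|s|}/P(G)$ by (L3). The function $\ell^\circ=1+\lambda(S-s)$ is feasible, by this bound on $\lambda$ and by (C1). If $\lambda>0$, then
$$\mathbb E\,\ell^\circ_+\mathbf 1_K=\lambda\int_{s-1/\lambda}^\infty\Psi(t)\,dt\le e\,P(G).$$
If $\lambda=0$, then $P(K)=P(G)$ and the same bound holds. Since $\ell_+\mathbf 1_K=\ell\,\mathbf 1_{K\cap\{\ell>0\}}$, accuracy makes the error in the objective uniformly smaller than $P(G)/10$. This proves (5).

By (C2) and (3), $P(\ell\ge1\mid G)\ge\beta:=c_1/10$. By (5) and Markov's inequality, $P(1\le\ell\le6/\beta\mid G)\ge\beta/2$. Lemma 3(a) now bounds $\mathbb E[\ell^2\mid G]$ by an absolute constant. Hence, for an absolute $T>0$, the set $E=\{\ell\ge-T\}$ has $P(E\mid G)\ge1-10^{-4}$.

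The log-concave function $t\mapsto P(K\cap\{\ell\ge t\})$ is at most $6P(G)$ at $t=1/2$ and at least $\beta P(G)$ at $t=1$. Therefore
$$P(K\cap E)\le6(6/\beta)^{2T+1}P(G).$$
So $E$ is an envelope, with $C_1=7(6/\beta)^{2T+1}$.

**The algorithm.** Build the tree and process it from the leaves upward. At each node, test $\mathbb R^d$ and the sets $E$ computed by Step 4 from any points returned by the children. If one of these is an envelope, return the sample mean from Step 3.

By Step 3, every point returned at a good node is central. By Step 4 and induction, every node on the path from Step 2 returns a point. In particular, the root returns a central point. ∎

## 5. Proof of Theorem 1

**Reduction to ranks.** Let $\bar Y$ be $Y$ clipped to $[-B,B]$. For every $f\in\mathcal M_B$, both $|Y-\bar Y|$ and $|\bar Y-f|$ are at most $|Y-f|$. After clipping and rescaling, we may therefore assume that labels and links take values in $[0,1]$. It suffices to attain error $C_q(\mathrm{opt}+\varepsilon)$ for $\varepsilon<1/2$.

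Fix $f^*=\sigma(\langle w^*,\cdot\rangle)$ with $|w^*|=1$ and $\|Y-f^*\|_q\le\mathrm{opt}+\varepsilon$. Put
$$J=\lceil q\log_2(1/\varepsilon)\rceil,\qquad p=\min(\varepsilon^q/J,\ 2^{-J-1}).$$
Draw a sample with the accuracy $\tau\le p$ required by Proposition 8. By Lemma 7, size $d(2/\varepsilon)^{C_q}$ suffices. From now on the sample is fixed and accurate.

Let $U$ be the population rank of the label, with ties broken as above. Then $U$ is uniform and $Y=F_Y^{-1}(U)$. Let $Q$ be the empirical quantile function of the labels. We have
$$\|Y-Q(U)\|_q^q\le\int_0^1|F_Y^{-1}-Q|=\int_0^1|F_Y-\hat F_Y|\le\tau.\tag{6}$$

The variables $Q(U_*)$ and $Q(U)$ have the same law. Both $Q(U_*)$ and $f^*$ are nondecreasing functions of $\langle w^*,X\rangle$. Since the monotone coupling minimizes $L^q$ distance, $\|Q(U_*)-f^*\|_q\le\|Q(U)-f^*\|_q$. Therefore
$$\rho:=\|Q(U)-Q(U_*)\|_q\le2\,\mathrm{opt}+4\varepsilon.\tag{7}$$

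**Guessing how the error is spread over the blocks.** Enumerate all powers of two $b\in[\varepsilon^q,1]$ and all positive integers $(k_j)_{1\le|j|\le J}$ with $\sum_jk_j\le3J$. Put $b_j=k_jb/J$. There are at most $(J+1)8^J=\mathrm{poly}(1/\varepsilon)$ guesses.

Let $o_j$ be as in Lemma 6. One guess takes the smallest admissible $b\ge\rho^q$ and $k_j=1+\lfloor Jo_j/b\rfloor$. Call it *correct*. It satisfies
$$b_j>o_j,\qquad\sum_jb_j\le6\max(\rho^q,\varepsilon^q).\tag{8}$$

**Choosing the levels.** For each guess and each $j$, let $\delta_j\le|\mathcal B_j|$ be the smallest power of two with $\Phi_j(\delta_j)\ge b_j$. Draw an interval as in Lemma 6, and let $u_j$ be its right endpoint. If there is no such power, take $\delta_j=|\mathcal B_j|$ and let $u_j$ be the right endpoint of $\mathcal B_j$. In this case $\chi_U(u_j)\le2\delta_j$ automatically.

In both cases, (2) gives
$$\delta_j\ge p,\qquad\Phi_j(\delta_j)\le2^qb_j.\tag{9}$$
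Draw the levels independently. For the correct guess, with probability at least $4^{-J}$,
$$\chi_U(u_j)\le3\delta_j\qquad\text{for all }j.\tag{10}$$
Repeat the draw $5\cdot4^J$ times per guess. With probability at least $0.99$, some run has the correct guess and satisfies (10). We analyze that run.

**A perceptron for all levels at once.** Let $L_j$ be the event that the label exceeds its empirical $u_j$-quantile, and let $H_j=\{U_*>u_j\}$. By (10),
$$P(L_j\triangle H_j)\le6\delta_j+\tau\le7\delta_j.$$
For a direction $w$, let $G_j$ be the halfspace where $\langle w,x\rangle$ is at most its empirical $u_j$-quantile. Then $|P(G_j)-u_j|\le\tau$.

Start from $w=e_1$. If $w$ ever equals zero, use $e_1$ in its place to define $G_j$ and the output. Put $A=16/\eta$. While some $j$ satisfies $\hat P(G_j\cap L_j)>A\delta_j$, do the following.

1. Apply Proposition 8 to $(G_j,L_j)$, obtaining $z_+$.
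2. Apply Proposition 8 to $(G_j^c,L_j^c)$, obtaining $z_-$.
3. Replace $w$ by $w+z_+-z_-$.

At such a step, $P(G_j\cap H_j)\ge(A-8)\delta_j$, and
$$P(G_j^c\cap H_j^c)=P(G_j\cap H_j)+u_j-P(G_j)\ge(A-9)\delta_j\ge7\delta_j/\eta .$$
So Proposition 8 applies in both calls. The point $z_+$ is central for $G_j\cap H_j$, and $z_-$ is central for $G_j^c\cap H_j^c$.

Given an event of probability at least $p$, the variable $\langle w^*,X\rangle$ has density at most $1/p$, and hence standard deviation $\gtrsim p$. Every unit linear form has conditional second moment at most $3/p$. By (C1) and centrality, $g=z_+-z_-$ therefore satisfies
$$\langle w,g\rangle\le0,\qquad\langle w^*,g\rangle\ge cp,\qquad|g|^2\le C/p.$$

After $k$ updates, $\langle w,w^*\rangle\ge ckp-1$ and $|w|^2\le1+Ck/p$. The loop thus stops after $O(p^{-3})$ updates. We discard any other run that exceeds this bound or in which a call returns no point. At termination,
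$$\chi_w(u_j)\le(A+9)\delta_j\qquad\text{for all }j.$$
Proposition 5, with (7)–(9), gives
$$\|Q(U_w)-Q(U_*)\|_q\le C_q(\mathrm{opt}+\varepsilon).\tag{11}$$

**Output.** Each completed run yields the monotone single-index model
$$f_w(x)=Q\big(\hat F_w(\langle w,x\rangle)\big).$$
Extend $Q$ by constants outside $[0,1]$. Since $|\hat F_w-F_w|\le\tau$,
$$\|f_w-Q(U_w)\|_q^q\le\int_0^1\big(Q(u+\tau)-Q(u-\tau)\big)\,du\le2\tau.$$
Together with (6), (7) and (11), this shows that one candidate has error at most $C_q(\mathrm{opt}+\varepsilon)$.

There are $\mathrm{poly}(1/\varepsilon)$ candidates. By Hoeffding's inequality, $\mathrm{poly}(1/\varepsilon)$ fresh samples estimate all their losses $\mathbb E|Y-f_w|^q$ to within $\varepsilon^q$, with probability $0.99$. Return the empirically best one. The four failure events (whitening, accuracy, levels and validation) have total probability at most $0.04$. ∎

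## 6. Proof of Theorem 2

The Lasso correlates $Y$ with $X$ globally. We correlate them within thin slabs orthogonal to the current estimate. For an exact model, this correlation vanishes at $w^*$ as the slabs become thin, whatever the design.

For $w\ne0$, put $u=w/|w|$ and $T=\langle u,X\rangle$. Let $\Pi$ be the projection onto $u^\perp$. Take $m$ fresh samples and set $h=m^{-1/2}$. Sort the samples into the bins
$$b_k=\{kh\le T<(k+1)h\},\qquad k\in\mathbb Z.$$
Within each bin, pair the samples in order of arrival, dropping the last one if their number is odd. Define
$$\hat g(w)=\frac1m\sum_{\text{pairs}}(Y-Y')\,\Pi(X-X'),\qquad\hat g(0)=\frac1m\sum_iY_iX_i,$$
and put $g=\mathbb E\hat g$.

**Lemma 9.** We have $\mathbb E\sup_{v\in\mathcal C}|\langle\hat g-g,v\rangle|\lesssim W/\sqrt m$. If $w\ne0$ makes an angle $\theta\le\pi/2$ with $w^*$, then also
$$|g|\lesssim\theta+h+\Delta,\qquad\langle g,w^*\rangle\ge\lambda\theta^2-C(\theta+h)(h+\Delta),$$
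where $\lambda=(\gamma/2)^{C}\le\gamma$.

*Proof.* Let $p_k=P(b_k)\le h$, let $N_k$ be the number of samples in $b_k$, and put $c_k=\Pi\operatorname{Cov}(Y,X\mid b_k)$. Bins of probability zero are ignored. Given the bin of every sample, the mean of $\hat g$ is $m^{-1}\sum_k2\lfloor N_k/2\rfloor c_k$. Hence
$$g=\sum_k\pi_kc_k,\qquad\max(0,\,p_k-1/m)\le\pi_k\le p_k.$$
For a unit vector $z\perp u$, (L3) gives
$$\mathbb E\langle z,X\rangle^2\mathbf 1_{b_k}\lesssim he^{-c|kh|}.\tag{12}$$

*Fluctuations.* By (12), $\sum_kp_k|c_k|^2\lesssim1$. Moving one sample from bin $k$ to bin $k'$ changes the conditional mean by at most $2(|c_k|+|c_{k'}|)/m$. By the Efron–Stein inequality, its expected Euclidean distance from $g$ is $O(m^{-1/2})$.

Given the bins, the pairs are independent. Symmetrize, separate the two members of each pair, and apply the contraction principle with $|Y-Y'|\le2$. This bounds the remaining fluctuation by
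$$\frac Cm\,\mathbb E\sup_{v\in\mathcal C}\Big|\sum_{i=1}^m\xi_i\langle\Pi X_i,v\rangle\Big|\lesssim\frac{W+1}{\sqrt m}.$$
For $w=0$, symmetrization and contraction apply directly.

*Upper bound.* Write $S=T\cos\theta+V\sin\theta$, where $V=\langle v,X\rangle$ for a unit vector $v\perp u$. Almost surely,
$$\sigma(S)=\text{const}+\int\mathbf 1_{\{S>s\}}\,d\sigma(s),$$
and $d\sigma$ has mass at most $2$. Put
$$\mu_k(s)=\min\{P(b_k,\,S>s),\ P(b_k,\,S\le s)\}.$$
On $b_k$ we have $|S-kh\cos\theta|\le h+\theta|V|$. One of the two events in the minimum therefore forces $\theta|V|\ge|s-kh\cos\theta|-h$. By (L3),
$$\mu_k(s)\lesssim h\exp\Big(-c|kh|-\frac{c\,(|s-kh\cos\theta|-h)_+}{\theta}\Big),$$
with the limiting interpretation at $\theta=0$. Use the first term in the exponent if $\theta>1$, and the second if $\theta\le1$. This yields
$$\sum_k\mu_k(s)\le\sum_k\sqrt{h\,\mu_k(s)}\lesssim\theta+h.\tag{13}$$

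By (12) and Cauchy–Schwarz,
$$p_k\,\big|\Pi\operatorname{Cov}(\mathbf 1_{\{S>s\}},X\mid b_k)\big|\lesssim\sqrt{h\,\mu_k(s)}.$$
The mismatch $\mathbb E[Y\mid X]-\sigma(S)$ contributes to $g$ a vector orthogonal to $u$ of norm at most $\Delta$, again by Cauchy–Schwarz. This proves the bound on $|g|$.

*Lower bound.* We have $\langle\Pi X,w^*\rangle=S-T\cos\theta$ and $p_k|\operatorname{Cov}(\mathbf 1_{\{S>s\}},T\mid b_k)|\le h\mu_k(s)$. So (13) gives
$$\langle g,w^*\rangle\ge\int\Gamma(s)\,d\sigma(s)-Ch(\theta+h)-\theta\Delta,\tag{14}$$
where
$$\Gamma(s)=\sum_k\pi_k\operatorname{Cov}(\mathbf 1_{\{S>s\}},S\mid b_k).$$
Every term of $\Gamma(s)$ is nonnegative.

Call $s$ *interior* if both $P(S>s)$ and $P(S\le s)$ are at least $\beta=\gamma^2/16$. By Cauchy–Schwarz, $\mathbb ES\mathbf 1_{\{S>s\}}$ is always at most $1/2$, and it is at most $\gamma/4$ unless $s$ is interior. Since $\mathbb E\sigma(S)S\ge\gamma$, the interior points have $d\sigma$-measure at least $\gamma$.

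Fix an interior $s$. We claim that the density of $(T,V)$ is at least $r$ on a disc of radius $r$ centered on the line $\{S=s\}$, where $r=(\gamma/2)^C$. By symmetry, assume $s\ge0$. The set
$$\{S>s+\beta/2,\ \ |(T,V)|\le3/\sqrt\beta\}$$
has probability at least $\beta/4$, so it contains a point of density $\gtrsim\beta^2$. The convex hull of this point and the central disc in (L3) contains a disc of radius $\gtrsim\beta^{3/2}$ centered on the line. Log-concavity proves the claim.

Let $(t_0,v_0)$ be the center of this disc. Suppose first that $h\le r^2\sin\theta/16$. At least $r\sin\theta/(8h)$ bins lie in $\{|T-t_0|\le r\sin\theta/8\}$. In each of them, consider the two rectangles $\pm(V-v_0)\in[r/4,r/2]$.

Each rectangle has probability at least $r^2h/4\ge4/m$, so $\pi_k\ge p_k/2$. On the rectangles, $\pm(S-s)\ge r\sin\theta/8$. With $S,S'$ drawn independently given $b_k$,
$$\operatorname{Cov}(\mathbf 1_{\{S>s\}},S\mid b_k)=\mathbb E\,(S-S')\mathbf 1_{\{S>s\ge S'\}}\ge\frac{r\sin\theta}4\Big(\frac{r^2h}{4p_k}\Big)^2.$$
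Summing over these bins and using $p_k\le h$ gives $\Gamma(s)\gtrsim r^6\theta^2$.

If instead $h>r^2\sin\theta/16$, then $r^6\theta^2\lesssim h^2$. In both cases, $\Gamma(s)\ge cr^6\theta^2-Ch^2$. Insert this into (14). ∎

**The iteration.** Put $\hat G(w)=\hat g(w)+\lambda(w/|w|-w)$ for $w\ne0$, and $\hat G(0)=\hat g(0)$. Let $G=\mathbb E\hat G$. Start from $w_0=0$ and iterate
$$w_{i+1}=\operatorname{Proj}_{\mathcal K\cap B_2^d}\big(w_i+\alpha\hat G(w_i)\big),\qquad\alpha=c_2\lambda,$$
where $c_2$ is a small absolute constant.

Suppose $|w|\le1$ and $D=|w-w^*|\le1$. If $w\ne0$, then
$$\theta\le\pi D/2,\qquad D^2\le(1-|w|)^2+\theta^2,\qquad\langle g,w\rangle=0,$$
and
$$\langle u-w,\,w^*-w\rangle\ge(1-|w|)^2-\theta^2/2.$$
Lemma 9 therefore gives
$$\langle G,w^*-w\rangle\ge\lambda D^2/2-C(D+h)(h+\Delta),\qquad|G|\lesssim D+h+\Delta.$$
Both bounds also hold at $w=0$, where $\langle G,w^*\rangle\ge\gamma-\Delta$ and $|G|\le1$.

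Put $\kappa=\alpha\lambda/8$. If $D\le R\le1$ and $h+\Delta\le c_2\lambda R$, then expanding the square gives
$$|w+\alpha G-w^*|\le(1-2\kappa)R.$$
The next iterate $w^+$ satisfies $|w^+-w^*|^2\le\langle w+\alpha\hat G-w^*,\,w^+-w^*\rangle$. Since $w^+\in\mathcal K$, it follows that
$$|w^+-w^*|\le(1-2\kappa)R+\sup_{v\in\mathcal C}|\langle\hat g-g,v\rangle|.\tag{15}$$

Let $\rho_i=(1-\kappa)^i$, and let $N$ be the first index with $\rho_N\le\delta$. At step $i<N$, use
$$m_i=\big\lceil C(N-i)^4W^2/(\kappa\rho_i)^2\big\rceil$$
fresh samples. Then $h\le c_2\lambda\rho_i/2$ at that step. By Lemma 9, Markov's inequality and a union bound, the supremum in (15) is at most $\kappa\rho_i$ at every step, with probability at least $0.9$.

If $2\Delta>c_2\lambda$, the theorem is trivial because the error is at most $2$. Otherwise, induction with (15) gives
$$|w_i-w^*|\le\max\{\rho_i,\ 2\Delta/(c_2\lambda)\}.$$
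Return $w_N$. Finally, $N\lesssim\kappa^{-1}\log(2/\delta)$ and
$$\sum_{i<N}m_i\lesssim\frac{W^2}{\kappa^2\delta^2}\sum_{j\ge1}j^4(1-\kappa)^{2(j-1)}\lesssim\frac{W^2}{\kappa^7\delta^2}.$$
Since $\kappa\ge(\gamma/2)^C$, this proves Theorem 2. ∎
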